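\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec}
\usepackage[margin=2.5cm]{geometry}

\setlist{noitemsep,topsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}
\titlespacing*{\subsection}{0pt}{\topsep}{.5em}

\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
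\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Rbar}{\overline{R}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{center}
\textbf{\Large SIMPLY CONNECTED SURFACES THAT ARE NOT}
\vspace{4mm}

\textbf{\Large DOMINATED BY A PRODUCT OF CURVES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}

\begin{quote}\small
\textbf{Abstract.} For surfaces of geometric genus at most one, Hodge theory does not obstruct the existence of a dominant rational map from a product of curves. We give two obstructions of a different kind, and with these we construct simply connected surfaces with $p_g=0$ and with $p_g=1$ that admit no such map. With four possible exceptions, every deformation class of surfaces of Kodaira dimension one with $\chi(\cO)>0$ contains a surface over~$\Qbar$ that is not dominated by a product of curves. One example is homeomorphic to, and has the same Chow motive as, a K3 surface that is so dominated. We also prove that a very general surface of general type with $p_g=K^2=1$ is not dominated by a product of curves.
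\medskip

\noindent\textit{AMS 2020 Mathematics Subject Classification:} 14J27, 14J29, 14E05, 14D06
\end{quote}

\section{Introduction}

Following Schoen~\cite{Schoen}, call a variety \emph{DPC} if it is the image of a dominant rational map from a product of curves. Our subject is this problem.

\begin{question}
\label{question}
Is every simply connected surface with $p_g\le 1$ DPC? Can one tell from the motive of a simply connected surface whether it is DPC?
\end{question}

Grothendieck had hoped that all varieties are DPC. Serre~\cite{GS} found a counterexample inside an abelian variety. Deligne (\cite{Deligne}, Section~7) and Schoen~\cite{Schoen} obtained simply connected ones, such as the very general surface of degree at least~$5$ in~$\mP^3$, by showing that their~$H^2$ cannot be built from Hodge structures of weight one. This method is silent when $p_g=0$, and because of the Kuga--Satake construction it is also silent when $p_g=1$. Moonen~\cite{Moonen} drew attention to this gap. He constructed many DPC surfaces with $p_g=1$ and proved that curves whose product dominates a very general K3 surface must have genus at least~$512$. More recently Chen and Gounelas~\cite{CG} excluded isotrivial families of \emph{smooth} curves in the primitive class on many surfaces of Picard number one. To our knowledge, no simply connected surface with $p_g\le 1$ has so far been shown not to be DPC.

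We show that both parts of Question~\ref{question} have a negative answer. Say that a relatively minimal elliptic surface $S\to B$ has \emph{type} $(g,\chi;m_1,\dots,m_r)$ if $B$ has genus~$g$, if $\chi(\cO_S)=\chi$, and if $m_1,\dots,m_r\ge2$ are the multiplicities of the multiple fibres ($r\ge0$). The Kodaira dimension of~$S$ is one precisely when
\begin{equation}
\label{eq:kod1}
2g-2+\chi+\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr)>0\,.
\end{equation}
For $\chi>0$ the type determines the deformation class, and $S$ is simply connected if and only if $g=0$ and there are at most two multiple fibres, of coprime multiplicities; see \cite{FM}, Chapters I and~II.

\begin{ThmA}
Consider a type that satisfies~\eqref{eq:kod1}. If $\chi=0$, every projective surface of this type is DPC. If $\chi>0$ and the type is not one of
\[
(0,1;2,3),\qquad (0,1;2,4),\qquad (0,1;3,3),\qquad (0,1;2,2,2),
\]
there is a projective surface of this type, defined over~$\Qbar$, that is not DPC.
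\end{ThmA}

Among the simply connected surfaces of Kodaira dimension one this leaves out a single deformation class. When there are two multiple fibres we can prescribe the Jacobian, and with it the motive.

\begin{ThmB}
\textup{(i)} Let $J\to\mP^1$ be a non-isotrivial complex elliptic surface with a section, whose fibre over~$t_1$ is smooth. Let $m_1,m_2\ge2$ be coprime, with $\{m_1,m_2\}\ne\{2,3\}$. For all but countably many $t_2\in\mP^1$, no projective surface of type $(0,\chi(\cO_J);m_1,m_2)$ with Jacobian~$J$ and with multiple fibres over $t_1$ and~$t_2$ is DPC.

\textup{(ii)} Let $J$ be the K3 surface $y^2=x^3+x+t^{12}$ over~$\Qbar$. Let $S$ be a surface of type $(0,2;3,5)$ with Jacobian~$J$ and with multiple fibres over $t=0$ and $t=7$. \textup{(}Such surfaces exist.\textup{)} Then $S$ and~$J$ are homeomorphic and have isomorphic rational Chow motives. The surface~$J$ is DPC and $S$ is not.
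\end{ThmB}

Our last result concerns the minimal surfaces of general type with $p_g=K^2=1$. They are simply connected and form one irreducible family~\cite{Catanese}, which contains five of the families of DPC surfaces found in~\cite{Moonen}.

\begin{ThmC}
A very general minimal complex surface of general type with $p_g=K^2=1$ is not DPC.
\end{ThmC}

\subsection{}
It is a familiar fact that multiple fibres force the curves on a surface to lift to a cover of the base, which is a strong restriction if this cover has genus at least two; see for instance~\cite{CSS}. A simply connected surface has no such cover. The new point is that one appears after reduction at a suitable valuation: a residue disc that contains singular fibres can behave as one more multiple fibre. This makes the reductions of the maps from a fixed curve to~$\mP^1$ rigid, and that is enough to rule out a product (Theorem~\ref{thm:crit}). The same argument shows that our examples contain only finitely many rational curves, a property that Ulmer~\cite{Ulmer} proved for very general elliptic surfaces over~$\mP^1$ with a section and $\chi\ge3$.

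The second obstruction (Proposition~\ref{prop:res}) is an identity between residues, for surfaces fibred over an elliptic curve. It was suggested by the convolution of sheaves on an elliptic curve, as in~\cite{Katz}, but its proof is elementary. Theorem~C follows from it by a degeneration.

\subsection{}
We do not decide whether every K3 surface is DPC, which is Schoen's question, nor do we settle the four types excluded in Theorem~A. In Remark~\ref{rem:K3} we indicate where the method stops.

\begin{notation}
(a) Curves and surfaces are smooth, projective and connected, over an algebraically closed field. This field has characteristic zero, except when it is the residue field of a valuation. Elliptic surfaces are relatively minimal.

(b) The property DPC is birational, and we also use it for open surfaces. It is unaffected by extension of the algebraically closed base field. A DPC surface is dominated by a product of \emph{two} curves, since at a general point of a larger product two of the coordinate directions span the tangent plane of the surface.

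(c) When working with $n$-torsion coefficients we fix a primitive $n$th root of unity. If $A$ is a free $\mZ/n\mZ$-module with trivial Galois action, Kummer theory then gives $H^1(L,A)=A\otimes L^*$ for the fields~$L$ that occur below.
\end{notation}

\section{Torsors and their reductions}

\subsection{}
\label{ssec:torsors}
Let $F$ be the function field of a curve~$B$, and let $J$ be an elliptic curve over~$F$. We also write~$J$ for the corresponding surface. The elliptic surfaces~$S$ with Jacobian~$J$ arise from the classes $[S]$ in the torsion group $H^1(F,J)$, and they have $\chi(\cO_S)=\chi(\cO_J)$. If $n[S]=0$, then $[S]$ is the image of a class $c\in H^1(F,J[n])$, and we write $S=S_c$. We use the following standard facts; see \cite{Ogg}, \cite{Shaf}, or \cite{CD}, Chapter~5.
\begin{enumerate}[label=(\alph*)]
\item The generic fibre of~$S_c$ has a point over an extension $L/F$ if and only if $c_L$ is the class of the torsor $[n]^{-1}(P)$ for some $P\in J(L)$.
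\item For $a\ge1$ there is a dominant rational map over~$B$ from~$S$ to the surface with class $a[S]$. In particular, $S$ dominates~$J$.
\item The multiplicity of the fibre of~$S_c$ over $x\in B$ is the order of $[S_c]$ in $H^1(F_x,J)$, where $F_x$ is the completion. If $J$ has good reduction at~$x$, this is the order of the restriction $\inv_x(c)\in H^1(F_x,J[n])=J_x[n]$.
\item If $J$ has a singular fibre, $H^1(F,J)\to\bigoplus_x H^1(F_x,J)$ is surjective. So at finitely many points of good reduction one can prescribe multiplicities at will, without creating other multiple fibres.
\end{enumerate}

\begin{lemma}
\label{lem:onevar}
Let $S\to B$ be an elliptic surface and $C\times D\dashrightarrow S$ a dominant map. If the composite map to~$B$ factors through $C$ or through~$D$, then $S\to B$ is isotrivial.
\end{lemma}

\begin{proof}
Suppose it factors through~$C$. Over an algebraic closure of the function field of~$C$ we get a non-constant map from~$D$ to the generic fibre. So this fibre is a quotient of the base change of the Jacobian of~$D$, and such a quotient is defined over the ground field.
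\end{proof}

\subsection{}
\label{ssec:red}
Let $R$ be a henselian discrete valuation ring with algebraically closed residue field~$k$ and with fraction field~$K$ of characteristic zero. Let $\Rbar$ be the valuation ring of~$\Kbar$. We freely replace~$K$ by finite extensions. Let $n$ be invertible in~$k$, and take $F=\Kbar(t)$.

The coordinate~$t$ determines the Gauss valuation~$v_t$ on~$F$, which has residue field~$k(t)$ and divisible value group. We say that $J$ has \emph{constant reduction} $E_0$ at~$v_t$ if it extends to an elliptic curve over the valuation ring of~$v_t$ with closed fibre $E_0\times_k k(t)$, for an elliptic curve $E_0$ over~$k$. In this case $J[n]$ becomes the constant group~$E_0[n]$ over the henselization~$F^h$. By Hensel's lemma, $(F^h)^*/n=k(t)^*/n$. Hence restriction to~$F^h$ gives a homomorphism
\[
H^1(F,J[n])\longrightarrow H^1\bigl(k(t),E_0[n]\bigr)=E_0[n]\otimes k(t)^*\,,\qquad c\mapsto\bar c\,.
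\]
Its formation is compatible with extensions of valued fields. For $z\in\mP^1(k)$, let $n_z$ be the order of $(1\otimes\ord_z)(\bar c)\in E_0[n]$, and put
\[
\delta(c)=-2+\sum_{z\in\mP^1(k)}\Bigl(1-\frac1{n_z}\Bigr)\,.
\]
The class~$\bar c$ cuts out a connected tame abelian cover $\Gamma\to\mP^1_k$ with ramification indices~$n_z$. By the Hurwitz formula, $\delta(c)$ has the same sign as $g(\Gamma)-1$.

\subsection{}
For $z\in\mP^1(k)$, let $\cO_z$ be the local ring of~$\mP^1_R$ at~$z$, and put $M_z=\Spec(\cO_z^h\otimes_R\Kbar)$. This is an integral scheme of dimension one, whose closed points are the points of $\mP^1(\Kbar)$ that reduce to~$z$.

\begin{lemma}
\label{lem:local}
Let $z\in\mA^1(k)$. Suppose $J$ extends to an elliptic curve over~$\cO_z$ with closed fibre~$E_0$, so that $J[n]=E_0[n]$ on~$M_z$. Over the function field of~$M_z$, every $c\in H^1(F,J[n])$ satisfies
\[
c=\sum_x\ \inv_x(c)\otimes(t-x)\,,
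\]
where $x$ runs through the points that reduce to~$z$.
\end{lemma}

\begin{proof}
The sum is finite. The difference of the two sides is unramified at every closed point of~$M_z$, so it lies in $H^1(M_z,E_0[n])$. This group vanishes because the smooth morphism $\mP^1_R\to\Spec(R)$ is locally acyclic.
\end{proof}

\section{An obstruction coming from a valuation}

\begin{theorem}
\label{thm:crit}
In the situation of\/~\textup{\ref{ssec:red}}, suppose $J$ has constant reduction at~$v_t$. Let $c\in H^1(F,J[n])$ and $S=S_c$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\delta(c)\ge0$, every rational curve on~$S$ is contained in a fibre of $S\to\mP^1$.
\item If $\delta(c)>0$ and $J$ is not isotrivial, then $S$ is not DPC.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $\delta(c)\ge0$, so that $g(\Gamma)\ge1$. Let $C$ be a curve over~$\Kbar$. After enlarging~$K$, fix a semistable model~$\cC$ of~$C$ over~$R$. Call a morphism $\phi\colon C\to\mP^1$ \emph{admissible} if it is non-constant and lifts to~$S$.

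\smallskip
\emph{Step 1. Residue curves.} Let $\phi$ be admissible, and use it to view $L=\Kbar(C)$ as a finite extension of~$F$. Let $w$ be one of the finitely many extensions of~$v_t$ to~$L$. Its residue field is the function field of a curve~$C_w$ over~$k$, which comes with a finite map $\phi_w\colon C_w\to\mP^1_k$. Let $C'_w\to C_w$ be the maximal connected abelian \'etale cover of exponent dividing~$n$. We claim that
\begin{equation}
\label{eq:factor}
\text{the composite } C'_w\to C_w\to\mP^1_k \text{ factors through } \Gamma\,.
\end{equation}

By \ref{ssec:torsors}(a), $c_L$ is the class of $[n]^{-1}(P)$ for some $P\in J(L)$. The point~$P$ extends over the valuation ring of~$w$, and $[n]^{-1}(P)$ extends to a finite \'etale scheme over this ring. As the reduction of~$J$ is constant, the reduction of~$P$ is a morphism $\bar P\colon C_w\to E_0$. Therefore $\phi_w^*(\bar c)$ is the class of the pull-back under~$\bar P$ of the \'etale cover $[n]\colon E_0\to E_0$. This class is unramified on all of~$C_w$, so it vanishes on~$C'_w$. This proves~\eqref{eq:factor}.

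It follows that $C_w$ is not rational; otherwise $C'_w=C_w\cong\mP^1_k$ would dominate~$\Gamma$.

\smallskip
\emph{Step 2. An admissible $\phi$ extends to a morphism $\cC_{\Rbar}\to\mP^1_{\Rbar}$.} Choose a finite extension~$K'$ of~$K$, with valuation ring~$R'$, over which $\phi$ is defined. Take it so large that each~$w$ has the same residue field as its restriction to~$K'(C)$. Then every extension of the Gauss valuation from $K'(t)$ to~$K'(C)$ has one of the fields $k(C_w)$ as residue field.

The scheme~$\cC_{R'}$ is normal, and its singularities are resolved by chains of rational curves. After further blowing up closed points we get a proper birational morphism $\cC'\to\cC_{R'}$, with rational exceptional curves, such that $\phi$ extends to $\cC'\to\mP^1_{R'}$. A component of the special fibre of~$\cC'$ that dominates~$\mP^1_k$ defines an extension of the Gauss valuation. So it is birational to some~$C_w$, and by Step~1 it is not rational. Thus all exceptional curves are contracted, and since $\cC_{R'}$ is normal the morphism descends to~$\cC_{R'}$.

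Write $\bar\phi\colon\cC_k\to\mP^1_k$ for the induced map on special fibres. It has the same degree as~$\phi$. In particular some component of~$\cC_k$ dominates~$\mP^1_k$, and this component is not rational. For $C=\mP^1$ and $\cC=\mP^1_R$ this is absurd, which proves~(i).

\smallskip
\emph{Step 3. If $\delta(c)>0$, the admissible maps of a given degree~$e$ have only finitely many reductions~$\bar\phi$.} Now $g(\Gamma)\ge2$. A fixed curve has only finitely many non-constant maps~$\gamma$ to~$\Gamma$ of bounded degree, in any characteristic: they form a scheme of finite type whose tangent spaces $H^0(\gamma^*T_\Gamma)$ are zero. If $Z$ is a component of~$\cC_k$ on which $\bar\phi$ is non-constant, then the normalization of~$Z$, with its map to~$\mP^1_k$, is one of the pairs $(C_w,\phi_w)$, and the degree is at most~$e$. The cover~$C'_w$ depends only on~$Z$. By~\eqref{eq:factor} there are only finitely many possibilities for~$\bar\phi|_Z$. At least one such component exists. As $\cC_k$ is connected, the constant values of~$\bar\phi$ on the other components are then determined.

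\smallskip
\emph{Step 4. Conclusion.} Under the hypotheses of~(ii), suppose $f\colon C\times D\dashrightarrow S$ is dominant. Let $\phi(x,y)$ be the composite map to~$\mP^1$. By Lemma~\ref{lem:onevar} it depends on both variables. For $y$ in a cofinite subset $D^\circ\subset D(\Kbar)$, the map~$f$ is defined along $C\times\{y\}$, and $\phi_y=\phi(-,y)$ is admissible, of a degree independent of~$y$. Choose $x\in C(\Kbar)$ such that $y\mapsto\phi(x,y)$ is non-constant on~$D^\circ$, and let $\bar x\in\cC(k)$ be its reduction.

The points $\phi(x,y)$ with $y\in D^\circ$ form a cofinite subset of $\mP^1(\Kbar)$, so their reductions fill up~$\mP^1(k)$. But these reductions are the points $\bar\phi_y(\bar x)$, which by Step~3 are finite in number. This is a contradiction.
\end{proof}

\section{Examples with two multiple fibres}

Two multiple fibres over~$\mP^1$ never give a cover of positive genus. If they lie close together, however, the rest of the line supplies a third branch point.

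\begin{proposition}
\label{prop:two}
Let $R$ be as in\/~\textup{\ref{ssec:red}}, and let $t_1\ne t_2$ be elements of~$R$ with the same reduction~$z$. Suppose $J$ extends to an elliptic curve over~$\cO_z$. Let $S\to\mP^1_{\Kbar}$ be an elliptic surface with Jacobian~$J$ whose only multiple fibres lie over $t_1$ and~$t_2$, with coprime multiplicities $m_1,m_2\ge2$ that are invertible in~$k$. Then all rational curves on~$S$ lie in fibres. If $J$ is not isotrivial and $\{m_1,m_2\}\ne\{2,3\}$, then $S$ is not DPC.
\end{proposition}

\begin{proof}
If $k$ has characteristic $p>0$, multiplying $[S]$ by a power of~$p$ does not change the multiplicities. By \ref{ssec:torsors}(b) we may therefore assume that the order~$n$ of~$[S]$ is invertible in~$k$. Write $S=S_c$, and let $E_0$ be the fibre of~$J$ at~$z$.

We use the coordinate $\tau=(t-t_1)/(t_2-t_1)$. The valuation ring of~$v_\tau$ dominates~$\cO_z$. Hence $J$ has constant reduction~$E_0$ at~$v_\tau$, and the henselization of~$F$ at~$v_\tau$ contains the function field of~$M_z$. Since $t_2-t_1$ is an $n$th power in~$\Kbar$, Lemma~\ref{lem:local} gives
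\[
\bar c=e_1\otimes\tau+e_2\otimes(\tau-1)\,,
\]
where $e_i=\inv_{t_i}(c)$ has order~$m_i$. The indices at $\tau=0,1,\infty$ are $m_1$, $m_2$ and $m_1m_2$. Thus
\[
\delta(c)=\frac{(m_1-1)(m_2-1)-2}{m_1m_2}\,.
\]
This is zero for $\{m_1,m_2\}=\{2,3\}$ and positive otherwise, and Theorem~\ref{thm:crit} applies.
\end{proof}

\subsection{Proof of Theorem B.}
(i) We may assume $t_1\ne\infty$. Let $k_0\subset\mC$ be a countable algebraically closed field over which $J$ and~$t_1$ are defined, and let $t_2\in\mC\setminus k_0$. Put $\epsilon=t_2-t_1$. Completing $\epsilon$ to a transcendence basis, we find an algebraically closed field $k\supset k_0$ with $\epsilon\notin k$ such that $\mC$ is algebraic over~$k(\epsilon)$. Apply Proposition~\ref{prop:two}, taking for~$R$ the henselization of $k[\epsilon]_{(\epsilon)}$, so that $\Kbar=\mC$.

(ii) The surface~$S$ exists by \ref{ssec:torsors}(d). The discriminant of~$J$ is $-16(4+27t^{24})$, which is a unit at the point $t=0$ in characteristic~$7$. Proposition~\ref{prop:two}, for the strict henselization of~$\mZ_{(7)}$, shows that $S$ is not DPC.

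The substitution $x=\lambda s^2$, $y=\lambda s^3$ is birational and turns the equation of~$J$ into
\[
\lambda^2(1-\lambda)s^6=\lambda s^2+t^{12}\,.
\]
Over a finite extension of~$\Qbar(\lambda)$ we can rescale $s$ and~$t$ to obtain the fixed curve $s^6=s^2+t^{12}$. So $J$ is DPC.

Because $3$ and~$5$ are odd and coprime, $S$ is one of Kodaira's homotopy K3 surfaces~\cite{Kodaira}, and by Freedman's theorem~\cite{Freedman} it is homeomorphic to~$J$. Finally, a relatively minimal elliptic surface and its Jacobian have isomorphic rational Chow motives, by~\cite{Kawabe}.\qed

\begin{remark}
With $t^6$ in place of~$t^{12}$, the surface~$J$ is rational, and $S$ is a simply connected surface over~$\Qbar$ with $p_g=0$ that is not DPC. On the other hand, \ref{ssec:torsors}(d) applied to $y^2=x^3+t^{6\chi}+1$ yields an isotrivial surface, and hence a DPC one, of every type with $g=0$ and $\chi>0$. So each of these examples can be deformed to a DPC surface.
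\end{remark}

\section{An obstruction coming from residues}

\subsection{}
\label{ssec:rho}
Let $E$ be a complex elliptic curve with a non-zero invariant differential~$du$. For a rational $1$-form~$\eta$ on~$E$, put
\[
\rho(\eta)=\sum_{u\in E}\ \res_u(\eta)\otimes u\ \in\ \mC\otimes_{\mZ}E(\mC)\,.
\]
The map~$\rho$ is $\mC$-linear and vanishes on exact forms. By the residue theorem, $\rho(\eta)$ does not change if $\eta$ is translated.

Let $S\to E$ be a surface fibred over~$E$. Let $\omega$ be a regular $1$-form on the generic fibre, and let $s$ be a rational function on~$E$ such that the bicanonical form $s\cdot(du\wedge\omega)^{\otimes2}$ is regular on~$S$. With $\nabla$ the Gauss--Manin connection, define a rational function~$\theta$ on~$E$ by
\[
\theta(u)=\int_{S_u}\omega\wedge\nabla_{\partial/\partial u}\,\omega\,.
\]

\begin{proposition}
\label{prop:res}
Suppose there is a dominant map $f\colon C\times D\dashrightarrow S$ such that the composite map to~$E$ factors neither through~$C$ nor through~$D$. Then $\rho(s\theta\,du)=0$.
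\end{proposition}

\begin{proof}
The map to~$E$ has the form $(x,y)\mapsto a(x)+b(y)$, with $a\colon C\to E$ and $b\colon D\to E$ non-constant. Let $X_u$ be its fibre over~$u$. Put $\alpha=a^*du$ and $\beta=b^*du$, and let $x_1,\dots,x_N$ be the zeros of~$\alpha$. Write $f^*(du\wedge\omega)=h\,\alpha\wedge\beta$. As $du$ pulls back to $\alpha+\beta$, we have $f^*\omega=h\beta=-h\alpha$ on~$X_u$.

Take $u$ general. Then $X_u$ is smooth, and $\alpha$ and~$\beta$ do not vanish at the two coordinates of any one of its points. The vector fields $\alpha^{-1}$ on~$C$ and $\beta^{-1}$ on~$D$ both lift $\partial/\partial u$. So $\alpha^{-1}-\beta^{-1}$ is a \v{C}ech cocycle, for the open sets $\{\alpha\ne0\}$ and $\{\beta\ne0\}$, that represents the Kodaira--Spencer class of~$X_u$. The integral of $f^*\omega\wedge\nabla_{\partial/\partial u}f^*\omega$ over~$X_u$ is equal to $\deg(f)\,\theta(u)$. It is also, up to a universal constant, the Serre duality pairing of the Kodaira--Spencer class with $(f^*\omega)^{\otimes2}$. Hence there is a constant $\kappa\neq0$ with
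\begin{equation}
\label{eq:theta}
\theta(u)=\kappa\sum_{i}\ \sum_{(x_i,y)\in X_u}\res_{(x_i,y)}\bigl(h^2\alpha|_{X_u}\bigr)\,.
\end{equation}

The bicanonical form $sh^2\alpha^2\beta^2$ is regular on $C\times D$, being the pull-back of a regular form. By the K\"unneth formula it is a finite sum $\sum_j q_j(x)\,q'_j(y)$ of products of regular quadratic differentials. Put $\psi_j=q_j/\alpha$ and $\gamma_j=q'_j/\beta^2$. Then $\psi_j$ is a rational $1$-form on~$C$ with poles only at the~$x_i$, and
\[
sh^2\alpha=\sum_j\psi_j(x)\,\gamma_j(y)\,.
\]
Let $G_j\in\mC(E)$ be the trace of the function~$\gamma_j$ under~$b$. The projection $X_u\to C$ is \'etale above the~$x_i$, and its fibre over~$x$ is $b^{-1}(u-a(x))$. So \eqref{eq:theta} gives
\[
s(u)\theta(u)=\kappa\sum_{i,j}\ \res_{x=x_i}\Bigl(G_j\bigl(u-a(x)\bigr)\,\psi_j(x)\Bigr)\,.
\]
Expanding $G_j$ in a Taylor series around $u-a(x_i)$ turns the right-hand side into a finite sum
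\[
\kappa\sum_{i,j}\sum_{\nu\ge0}\ r_{ij\nu}\,G_j^{(\nu)}\bigl(u-a(x_i)\bigr)\,,
\]
with constants $r_{ij\nu}$ such that $r_{ij0}=\res_{x_i}(\psi_j)$. Multiply by~$du$ and apply~$\rho$. The terms with $\nu\ge1$ are exact, and by translation invariance we are left with
\[
\rho(s\theta\,du)=\kappa\sum_j\Bigl(\sum_i\res_{x_i}\psi_j\Bigr)\,\rho(G_j\,du)\,.
\]
This is zero by the residue theorem on~$C$.
\end{proof}

\begin{proposition}
\label{prop:S0}
Let $E$ be the elliptic curve $Y^2=X^3-X+1$, and let $S_0\to E$ be the elliptic surface with generic fibre
\[
z^2=w^3-3w+2Y\,.
\]
Then $S_0$ is a non-isotrivial surface with $\chi(\cO_{S_0})=1$, and it is not DPC.
\end{proposition}

\begin{proof}
The $j$-invariant is $1728/(1-Y^2)$, and there are nodal fibres over the six points with $Y=\pm1$. Let $\tau$ be a local parameter at the origin of~$E$. With $w'=\tau^2w$ and $z'=\tau^3z$ we get the equation $z'^2=w'^3-3\tau^4w'+2\tau^6Y$. It is minimal, with a fibre of type~$\mathrm{I}_0^*$, because $\tau^6Y$ vanishes to order~$3$. So the Euler number is~$12$ and $\chi=1$.

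Take $\omega=dw/z=\tau\,dw'/z'$. The form $du\wedge\omega$ is regular on~$S_0$ and is divisible by~$\tau$ near the fibre over the origin. Hence in~\ref{ssec:rho} we may take $s=X$. As functions of~$Y$, the periods of~$\omega$ satisfy Legendre's equation
\[
(1-Y^2)\,\Pi''-2Y\,\Pi'-\tfrac5{36}\,\Pi=0\,,
\]
whose Wronskian is $1/(1-Y^2)$. Therefore $s\theta\,du$ is a non-zero multiple of $\eta=X\,dY/(1-Y^2)$.

The residue of~$\eta$ is $-X/2$ at a point with $Y=1$, and $X/2$ at the opposite point. The only other possible pole is the origin, which does not contribute to~$\rho$. The points with $Y=1$ are
\[
P=(1,1)\,,\qquad 2P=(-1,1)\,,\qquad -3P=(0,1)\,.
\]
It follows that
\[
\rho(\eta)=-\sum_{Y(u)=1}X(u)\otimes u=-(1\otimes P-1\otimes2P)=1\otimes P\,.
\]
As $X(6P)=1/4$, the point~$P$ has infinite order by the Nagell--Lutz theorem. So $\rho(\eta)\ne0$. Proposition~\ref{prop:res} and Lemma~\ref{lem:onevar} together exclude any dominant map $C\times D\dashrightarrow S_0$.
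\end{proof}

\section{Surfaces of Kodaira dimension one}

To reach the remaining types over~$\mP^1$, we crowd the singular fibres of~$J$ into $\chi$ residue discs. Each of these can then be made into a branch point of~$\Gamma$.

\subsection{}
\label{ssec:J}
Let $\chi\ge1$, $r\ge0$ and $n\ge1$ be given. Choose a prime $p>\max(31,\,n,\,r+\chi)$, and let $R$ be the strict henselization of~$\mZ_{(p)}$, so that $\Kbar=\Qbar$. Put $Q(t)=(t+1)(t+2)\cdots(t+\chi)$ and define
\[
J\colon\ y^2=x^3+x+1+\frac{p}{Q(t)^5}\,.
\]
A minimal equation is $y^2=x^3+Q^4x+Q^6+pQ$. From this we read off that $J$ is non-isotrivial with $\chi(\cO_J)=\chi$, and that its fibres over $t=-1,\dots,-\chi$ are of type~II. The first equation defines an elliptic curve over an open neighbourhood in~$\mP^1_R$ of $\mP^1_k\setminus\{Q=0\}$, with constant reduction $E_0\colon y^2=x^3+x+1$. Let
\[
\Sigma=\{1,\dots,r\}\cup\{-1,\dots,-\chi\}\subset\mP^1(k)\,.
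\]

\begin{proposition}
\label{prop:lift}
Let $(e_z)_{z\in\Sigma}$ be elements of~$E_0[n]$ with sum zero. There is a class $c\in H^1(F,J[n])$ with $\bar c=\sum_{z}e_z\otimes(t-z)$ such that the fibre of~$S_c$ over $t=i$ has multiplicity equal to the order of~$e_i$, for $i=1,\dots,r$, and such that $S_c$ has no other multiple fibres.
\end{proposition}

\begin{proof}
Let $U=\mP^1_K\setminus\{1,\dots,r\}$, and let $W\subset U$ be the open set over which $J$ is smooth. Write $j\colon W\to U$ and $\iota\colon U\to\mP^1_K$ for the inclusions. Put $\cG=R\iota_*\,j_!J[n]$, and let $\Psi$ be its complex of nearby cycles on~$\mP^1_k$.

By proper base change, $H^1(\mP^1_k,\Psi)=H^1(U_{\Kbar},j_!J[n])$. By local acyclicity, $\Psi$ is the constant sheaf $E_0[n]$ on $V=\mP^1_k\setminus\Sigma$. So there is an exact sequence
\[
H^1(U_{\Kbar},j_!J[n])\longrightarrow H^1(V,E_0[n])\longrightarrow\bigoplus_{z\in\Sigma}H^2_{\{z\}}(\mP^1_k,\Psi)\,,
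\]
in which the first arrow induces the map $c\mapsto\bar c$ at the generic points.

We show that the last term is zero. Nearby cycles commute with Verdier duality (\cite{Illusie}, Th\'eor\`eme~4.2), and by the Weil pairing the dual of~$\cG$ is $\iota_!Rj_*J[n]$, shifted by~$2$. Hence $H^2_{\{z\}}(\mP^1_k,\Psi)$ is dual to $H^0(M_z,\iota_!j_*J[n])$. A section of $\iota_!j_*J[n]$ over the irreducible scheme~$M_z$ is determined by its generic value, so it vanishes as soon as its germ at one point vanishes. For each $z\in\Sigma$, the integer point $t=z$ of~$M_z$ is a point where the whole stalk is zero. For $z\in\{1,\dots,r\}$ this is due to~$\iota_!$. For the other~$z$ it holds because the monodromy~$T$ around a fibre of type~II has $\det(T-1)=1$.

Thus the element $\sum e_z\otimes(t-z)$ of $H^1(V,E_0[n])$ lifts to $H^1(U_{\Kbar},j_!J[n])$. Let $c\in H^1(F,J[n])$ be the image of a lift. It is locally trivial at all points of~$U_{\Kbar}$, so $S_c$ has no multiple fibres there. For $1\le i\le r$, Lemma~\ref{lem:local} gives $c=\inv_i(c)\otimes(t-i)$ over the function field of~$M_i$. Reducing this equality and taking the order at~$i$, we find $\inv_i(c)=e_i$. Now use \ref{ssec:torsors}(c).
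\end{proof}

\subsection{Proof of Theorem A.}
If $\chi=0$, all reduced fibres are smooth and the fibration is isotrivial. After a finite base change the surface becomes birational to a product, so it is DPC. From now on, $\chi\ge1$.

\smallskip
\emph{The case $g=0$ and $\chi\ge2$.} Let $\ell>\max(\chi,m_1,\dots,m_r)$ be a prime, and take $n=\ell\,m_1\cdots m_r$ in~\ref{ssec:J}. Choose $e_i\in E_0[n]$ of order~$m_i$ for $1\le i\le r$, and an element~$e$ of order~$\ell$. Put
\[
e_{-2}=\dots=e_{-\chi}=e\,,\qquad e_{-1}=-(\chi-1)e-(e_1+\dots+e_r)\,.
\]
The orders of these $\chi$ elements are divisible by~$\ell$. Proposition~\ref{prop:lift} gives a surface~$S_c$ of the required type with
\[
\delta(c)\ge-2+\chi\Bigl(1-\frac1\ell\Bigr)+\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr)\,.
\]
By~\eqref{eq:kod1} this is positive if $\ell$ is large, and then $S_c$ is not DPC by Theorem~\ref{thm:crit}.

\smallskip
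\emph{The case $g=0$ and $\chi=1$.} Let $n$ be the least common multiple of the~$m_i$. We can choose $e_i\in E_0[n]\cong(\mZ/n\mZ)^2$ of order~$m_i$ such that $e_{-1}=-\sum e_i$ has order~$n$. Indeed, for each prime~$\ell$, put the $\ell$-part of one~$e_i$ for which $\ord_\ell(m_i)$ is maximal in the first factor, and the $\ell$-parts of the others in the second. The resulting surface has
\[
\delta(c)=\Bigl[-1+\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr)\Bigr]-\frac1n\,.
\]
The bracket is a positive multiple of~$1/n$, so $\delta(c)\ge0$. Equality means that $(m_1,\dots,m_r,n)$ is one of the euclidean signatures $(2,3,6)$, $(2,4,4)$, $(3,3,3)$, $(2,2,2,2)$. These give the four excluded types. In all other cases Theorem~\ref{thm:crit}(ii) applies.

\smallskip
\emph{The case $g\ge1$.} By \ref{ssec:torsors}(b) and~(d) it suffices to find a surface~$J$ with a section, with the given $g$ and~$\chi$, that is not DPC. For $g=1$, pull back the surface~$S_0$ of Proposition~\ref{prop:S0} along an isogeny of degree~$\chi$; the result dominates~$S_0$. For $g\ge2$, take a hyperelliptic curve~$B$ of genus~$g$ over~$\Qbar$, and a function~$h$ on~$B$ whose only pole is at a Weierstrass point and has order~$6\chi$. Let $J$ be given by $z^2=w^3-3w+2h$. It is non-isotrivial with $\chi(\cO_J)=\chi$. Non-constant maps from a curve to~$B$ are rigid, so any map $C\times D\dashrightarrow B$ factors through a projection, and we conclude by Lemma~\ref{lem:onevar}.\qed

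\begin{remark}
\label{rem:K3}
An elliptic K3 surface has $\chi=2$ and $r=0$. The above construction then gives $\delta(c)=-2/\ell$, which tends to zero from below. No other choice of valuation will make Theorem~\ref{thm:crit} apply, because a K3 surface carries an ample divisor whose components are rational, in conflict with part~(i). For the four excluded types we have $\delta(c)=0$. There part~(i) applies, but $\Gamma$ is an elliptic curve and Step~3 of the proof breaks down.
\end{remark}

\section{Surfaces of general type with $p_g=K^2=1$}

We need to know that the property DPC specializes. The argument is the one used by Matsusaka~\cite{Matsusaka} for ruled varieties.

\begin{lemma}
\label{lem:spec}
Let $R=\mC[[\epsilon]]$, with fraction field~$K$. Let $\cS$ be a smooth quasi-projective $R$-scheme whose two fibres are geometrically irreducible of dimension~$2$. If $\cS_{\Kbar}$ is DPC, so is the special fibre.
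\end{lemma}

\begin{proof}
After a finite extension of~$K$ we have a dominant map $C\times D\dashrightarrow\cS_K$, where $C$ and~$D$ have regular semistable models $\cC$ and~$\cD$. The only singularities of $\cC\times_R\cD$ are ordinary double points, at the pairs of nodes. Blowing them up gives a regular model, with quadrics as exceptional divisors.

Let $\overline{\cS}$ be a projective closure of~$\cS$ over~$R$. By Hironaka's theorem, further blow-ups in regular centres give a model~$\cX$ with a surjective morphism $\cX\to\overline{\cS}$. Each component of the special fibre of~$\cX$ is either birational to the product of a component of~$\cC_{\mC}$ and one of~$\cD_{\mC}$, or is birational to an exceptional divisor and therefore ruled. In both cases it is birational to a product of two curves. One of these components dominates the special fibre of~$\cS$.
\end{proof}

\subsection{Proof of Theorem C.}
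By Catanese~\cite{Catanese}, the canonical models of the minimal surfaces with $p_g=K^2=1$ are complete intersections of two sextics in the weighted projective space $\mP(1,2,2,3,3)$, and a general such intersection is a surface of this kind. We prove that the surface is not DPC when the coefficients of the two sextics are algebraically independent over~$\mQ$. All these surfaces are base changes of the geometric generic member of the family, so it is enough to treat one of them, over any algebraically closed field.

Use coordinates $(x_0,X,w,Y,z)$ of weights $(1,2,2,3,3)$, and let
\[
F_1=Y^2-X^3+Xx_0^4-x_0^6\,,\qquad F_2=z^2-w^3+3wx_0^4-2Yx_0^3\,.
\]
On the chart $x_0=1$ these equations define a smooth affine open part of the surface~$S_0$ of Proposition~\ref{prop:S0}. (Degenerate members with a properly elliptic resolution are studied in~\cite{DR}.)

Choose sextics $G_1$ and~$G_2$ whose coefficients are algebraically independent complex numbers. Over $R=\mC[[\epsilon]]$, let $\cS$ be the $R$-smooth locus of the scheme
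\[
F_1+\epsilon G_1=F_2+\epsilon G_2=0\,,\qquad x_0=1\,.
\]
Its special fibre is birational to~$S_0$ and so is not DPC. By Lemma~\ref{lem:spec}, neither is~$\cS_{\Kbar}$. Since the coefficients of $F_1+\epsilon G_1$ and $F_2+\epsilon G_2$ are algebraically independent over~$\mQ$, this proves the theorem.\qed

\end{document}
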